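\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\rat}{rat}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{Res}

\title{Toroidal Compactifications of Moduli Spaces of Dynamical Systems on the Projective Line and Rescaling Limits of Every Period}
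\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a structure theorem of Deligne--Mumford type for moduli spaces of rational maps of degree $d$. Marking $N$ iterates of every critical point gives a projective compactification which records the non-monomial rescaling limits of period less than $N/2$. For $n\le N/4$, the $n$-th iteration extends to a morphism from it to the Chow quotient. We show that its boundary has normal crossings, up to a finite abelian quotient, at the limit of any family without Latt\`es cycles. This holds for all large $N$, and for one of $2d-1$ values of $N$ fixed in advance. For polynomials it holds at every point and every level. Critical orbit relations may be imposed throughout.
\end{abstract}

\section{Introduction}

Fix an integer $d\ge2$, and let $\rat_d=\Rat_d/\PGL_2$ be the moduli space of complex rational maps of degree $d$. A meromorphic family $f_t$ which leaves $\rat_d$ as $t\to0$ may still converge at small scales. A \emph{rescaling limit} of period $p$ (\cite{Kiwi}) is a map of degree at least two of the form
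\[ g=\lim_{t\to0}\gamma_t^{-1}\circ f_t^p\circ\gamma_t,\qquad \gamma_t\in\PGL_2 . \]
One family can have several rescaling limits of different periods, and they are arranged on a tree of spheres (\cite{Arfeux}).

One would like a compactification which does for these trees what $\ol M_{0,n}$ does for pointed curves. Its boundary should record the degenerations, and it should have normal crossings, with coordinates read off from the marked points. The compactifications given by geometric invariant theory (\cite{Silverman}, \cite{Schmitt}) record too little; see \cite{KiwiNie}. Gotou's Chow quotient $Y_d$ (\cite{Gotou}), which is the starting point of this paper, treats period one, and iteration is obtained there as a rational map $Y_d\dashrightarrow Y_{d^n}$. Higher periods call for a sequence of spaces, since already for $d=2$ no finite sequence of blow-ups resolves all iterates (\cite{DeMarco}).

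The natural candidates come from marking critical orbits. The resulting open varieties are smooth by the transversality theorem of Thurston and Epstein (\cite{DH}, \cite{Epstein}). At infinity this transversality fails: the defining equations, extended to the space of admissible covers, can have whole components in the boundary (\cite{RS}). The boundary has been analyzed for certain curves of bicritical maps (\cite{RS}, \cite{Hironaka}, \cite{KiwiTrans}). For polynomials, toroidal compactifications of the ramification strata, with no marked orbits, are constructed in \cite{HeWu}, and the periods and degrees of rescaling limits are classified in \cite{HNW}. Here we determine the local structure of the boundary in arbitrary degree and dimension.

A \emph{portrait} specifies a finite marked set $A$ containing the critical points, a marked set $B\supset A\cup f(A)$, the set $C=f^{-1}(B)$, and the action of $f$ on them (Definition~\ref{def:portrait}). The moduli space $U$ of maps with a given portrait is a closed subvariety of $M_{0,B}\times M_{0,C}$, which the cross-ratios embed in a torus. Let $X$ be the normalized closure of $U$ in a sufficiently fine projective toric variety. It maps to $\ol M_{0,B}\times\ol M_{0,C}$. We call $X$ \emph{toroidal} at a point if the germ of $(X,X\setminus U)$ there is
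\[ (\C^k,\{z_1\cdots z_r=0\})/H \]
for a finite subgroup $H\subset(\C^\times)^r$.

\begin{theorem}[Theorem~\ref{thm:main}]
The variety $X$ is toroidal at the limit of every saturated family without Latt\`es cycles. The local coordinates can be taken to be monomials, with rational exponents, in cross-ratios of marked points.
\end{theorem}

A Latt\`es cycle is a rescaling with a flexible Latt\`es limit, or its degenerate form, a tent map on a segment of the tree (Definition~\ref{def:lattes}). Saturation asks that the critical orbits be marked all the way around certain cycles of spheres whose return map has finite order (Definition~\ref{def:saturated}). It is achieved by marking longer orbits. A portrait has \emph{level} $N$ if $B$ consists of the points $f^j(c)$ with $c$ critical and $0\le j\le N$, and $A$ consists of those with $j<N$. When the critical points are simple and no relation is imposed, $U$ is a finite cover of a dense open subset of $\rat_d$.

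\begin{theorem}[Theorem~\ref{thm:levels}]
Let $f_t$ be a family without Latt\`es cycles which is not persistently postcritically finite. Its limit is a toroidal point at every sufficiently large level. For each $N_0\ge2$, it is a toroidal point at one of the levels $(6d-6)^jN_0$, $0\le j\le 2d-2$.
\end{theorem}

\begin{theorem}[Theorem~\ref{thm:poly}]
For every portrait of polynomials, $X$ is toroidal everywhere. It is thus a projective orbifold with normal crossing boundary.
\end{theorem}

These spaces carry the dynamical information that one wants.

\begin{theorem}[Proposition~\ref{prop:record}, Theorem~\ref{thm:iterate}]
At level $N$, the limit of a family in $X$ determines all its rescaling limits of period less than $N/2$ which are not conjugate to $z^{\pm e}$. For $n\le N/4$, the map $f\mapsto f^n$ extends to a morphism $X\to Y_{d^n}$.
\end{theorem}

The main tool is a non-Archimedean contraction principle. A quadratic differential $q$ depending on $t$ has a norm $|q|_v$ at each point $v$ of the Berkovich tree, and we put $\|q\|=\sup_v|q|_v$. Let $I$ be the set of points at which some iterate of $f$ reduces to the identity.

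\begin{theorem}[Corollary~\ref{cor:contraction}]
If $f$ has no Latt\`es cycle, then every $q$ with at most simple poles satisfies
\[ \|q-f_*q\|\ \ge\ \sup_{v\notin I}|q|_v . \]
After replacing $f$ by a suitable iterate, equality holds for all $q$.
\end{theorem}

The operator $1-f_*$ is the differential of the equations of $U$, so transversality at infinity fails only along $I$. We compute the size of this failure, multiplied over twists by roots of unity, and find that it depends only on a metric tree. This forces the logarithmic Gauss map of $U$ to extend, and toroidality follows.

Several ideas are borrowed. The area argument is Thurston's (\cite{DH}), and limits of almost invariant differentials were studied in \cite{HSS}. The set $I$ comes from Rumely's locus of id-indifference (\cite{Rumely}), and we count its components by the method of \cite{Kiwi}. The toric flattening is Tevelev's (\cite{Tevelev}), and our criterion for toroidality is a logarithmic variant of Nobile's theorem (\cite{Nobile}).

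We prove no structure theorem at Latt\`es cycles, and the toric variety is not explicit. For general rational maps we do not prove that a single level is toroidal at all remaining points.

Section~\ref{sec:prelim} fixes notation and treats quadratic differentials. Section~\ref{sec:toric} gives the criterion for toroidality, and Section~\ref{sec:dyn} proves the contraction principle. Section~\ref{sec:structure} proves the structure theorem, and Section~\ref{sec:conseq} derives its consequences. Section~\ref{sec:example} gives an example in which the equations are not transverse.

\section{Preliminaries}\label{sec:prelim}

\subsection{Arcs}

Let $K$ be the algebraically closed field of convergent Puiseux series in $t$, with $|t|=e^{-1}$, valuation ring $\OO$ and residue field $\C$. We evaluate its elements at small real $t>0$. An \emph{arc} in a variety is a $K$-point. An arc $y$ in a projective variety has a limit $\lim y$.

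We use curve selection in the following form. If $\mathcal X$ is flat and of finite type over $R=\C\{t^{1/e}\}$, then every closed point of its special fiber is the specialization of a $K$-point, which may be chosen in any dense open subset of the generic fiber.

\subsection{The Berkovich Tree}

See \cite{BR} and \cite{Kiwi} for background. Let $\HH$ be the tree of closed discs $\zeta(a,r)$ with $a\in K$ and $r>0$, with its hyperbolic metric and metric topology. A point $v=\zeta(a,r)$ is of type II if $r=|s|$ for some $s\in K$. The coordinate $(z-a)/s$ then identifies the set $\PP^1_v$ of directions at $v$ with $\PP^1(\C)$. We regard a direction as an open disc, and every open disc below is a direction at a type II point. For a finite set $A\subset\PP^1(K)$, let $T_A\subset\HH$ be its convex hull.

A map $f\in\Rat_d(K)$ acts on $\HH$. At a type II point it has a tangent map $f_v:\PP^1_v\to\PP^1_{f(v)}$. In coordinates at $v$ and $f(v)$, the maps $f_t$ converge to $f_v$ locally uniformly outside a finite set. The slope of $f$ in a direction $D$ is the multiplicity $m_D$ of $f_v$ at $D$, and $\sum_{f(w)=u}\deg f_w=d$. The rescaling limits are the return maps of degree at least two at periodic points.

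We need one standard fact about residue characteristic zero.
\begin{quote}
(D) If $D$ contains no critical point of $f$, or if $f_v(D)$ contains no critical value of $f$, then $f$ maps $D$ isomorphically onto $f_v(D)$.
\end{quote}
The first case follows by reducing the Wronskian (\cite{Faber}). The second holds because finite \'etale covers of a disc are trivial (\cite[\S6.3]{Berkovich}). In particular, a critical direction of $f_v$ contains a critical point of $f$. If $D$ contains a point $x$, then $f_v(D)$ contains $f(x)$ or a critical value. Induction gives the following.
\begin{quote}
(P) If $D$ contains a critical point, then for $j\ge1$ its $j$-th image under the tangent maps contains $f^i(c)$ for some critical point $c$ and some $1\le i\le j$.
\end{quote}

\subsection{Differentials}

For a rational $k$-differential $\omega=\phi\,dz^k$, $k\in\mathbb Z$, and $v=\zeta(a,r)$, put $|\omega|_v=|\phi|_v\,r^k$. This does not depend on the coordinate. Suppose $v$ is of type II and $|\omega|_v=|t^\alpha|$. Then $t^{-\alpha}\omega$ converges to a nonzero differential $\wt\omega_v$ on $\PP^1_v$. The function $\log|\omega|$ is piecewise linear, with
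\begin{equation}\label{eq:slope}
\text{slope in the direction }D=-(\ord_D\wt\omega_v+k).
\end{equation}
Moreover $|f^*\omega|_v=|\omega|_{f(v)}$, and the reduction of $f^*\omega$ at $v$ is $f_v^*\wt\omega_{f(v)}$. We check inequalities between norms at type II points and extend them by continuity.

Let $\QQ$ be the space of quadratic differentials over $K$ with at most simple poles, and $Q(A)$ the subspace of those with poles in $A$. Let $\QQ^\circ$ and $Q(A)^\circ$ be the unit balls for $\|q\|=\sup_v|q|_v$. The pushforward $f_*q\in\QQ$ is the sum of the pullbacks of $q$ by the inverse branches of $f$. Hence
\begin{equation}\label{eq:push}
|f_*q|_u\le\max_{f(w)=u}|q|_w,\qquad
|f^*f_*q-q|_w\le\max_{\substack{w'\ne w\\ f(w')=f(w)}}|q|_{w'}\quad\text{if }\deg f_w=1 .
\end{equation}

\begin{lemma}\label{lem:max}
Let $0\ne q\in\QQ$. The set $\{|q|>1\}$ has finitely many components. Let $Y\subset\HH$ be open and connected, with $\sup_Y|q|>\sup_{\partial Y}|q|$. Then $|q|$ attains its maximum over $Y$ on a compact finite forest $E$ contained in the hull of the poles of $q$. On $E$ the poles of $\wt q$ have order at most two, and the double poles are the directions along $E$. At an \emph{extremal} point of $E$, meaning an isolated point or an end point, $\wt q$ has at least three poles, and at least two are simple.
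\end{lemma}

\begin{proof}
The function $|q|$ has finitely many pieces on the hull of the zeros and poles of $q$. It tends to zero at the ends of this hull and decreases strictly away from it. This gives the finiteness assertions, and shows that extremal points are of type II. The rest follows from \eqref{eq:slope}, because the orders of $\wt q_v$ sum to $-4$ and every pole direction of $\wt q_v$ contains a pole of $q$.
\end{proof}

For an open disc $D=\{|z|<1\}$ with boundary point $v$, expand $q=\sum c_jz^j\,dz^2$ on a thin boundary annulus and put
\[ \rho_D(q)=\sup_{j<0}|c_j| . \]
This is the distance, measured at $v$, from $q$ to the bounded holomorphic differentials on $D$. It is therefore preserved by isomorphisms of discs. We have $\rho_D(q)\le|q|_v$, with equality if $\wt q_v$ has a pole at $D$.

Put $\omega_{ab}=d\log\frac{z-a}{z-b}$. The residue pairing identifies $Q(A)$ with the cotangent space of $M_{0,A}$. Under this identification the logarithmic differentials of cross-ratios are the products $\omega_{ab}\,\omega_{a'b'}$, with four distinct points of $A$. We call them \emph{cross-ratio differentials}. They lie in $\QQ^\circ$.

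\begin{lemma}\label{lem:remove}
Let $\#A\ge3$.
\begin{enumerate}
\item If $q\in\QQ$ and $\rho_D(q)\le1$ for all open discs $D$ disjoint from $A$, then $q\in Q(A)+\QQ^\circ$.
\item The module $Q(A)^\circ$ has a basis of cross-ratio differentials, whose labels depend only on the labelled tree $T_A$. The same labels give a basis of $Q(A)$ for every configuration.
\item If $q\in\QQ^\circ$, then $\int_{\PP^1(\C)}|q_t|=O(\log(1/t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A^+\supset A$ be a finite set containing the poles of $q$, and let $p\in A^+\setminus A$. Let $D$ be the largest open disc with $D\cap A^+=\{p\}$. Choose the coordinate so that $p=0$, $D=\{|z|<1\}$ and $1,\infty\in A^+$. Take a fourth point $c\in A^+$, so $|c|\ge1$. The cross-ratio differential
\[ e_p=\frac{dz^2}{z(1-z)(1-z/c)} \]
has residue $1$ at $p$. The residue $\lambda$ of $q$ at $p$ satisfies $|\lambda|=\rho_D(q)\le1$. Thus $q-\lambda e_p$ satisfies the hypothesis and has no pole at $p$. Induction proves (1).

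Apply this procedure to $Q(A)^\circ$, removing all but three points of $A$ in a fixed order. The $e_p$ generate $Q(A)^\circ$, and their matrix of residues is triangular with nonzero diagonal for every configuration. This proves (2). Finally, the integral of $|e_p|$ over the complex sphere grows at most logarithmically as $c$ approaches $1$ or $\infty$. This gives (3).
\end{proof}

\section{Compactifications of Subvarieties of Tori}\label{sec:toric}

Let $U$ be a smooth closed subvariety of pure dimension $k$ in a torus $\TT$. For a smooth projective toric variety $P\supset\TT$, let $\ol U$ be the closure of $U$ and $X$ its normalization. We write $O_\sigma$ for the orbit of a cone $\sigma$. The \emph{residue class} of an arc $y\in U(K)$ is
\[ [y]=\{y'\in U(K)\mid |\chi(y')/\chi(y)-1|<1\text{ for every character }\chi\}. \]
The \emph{Gauss map} sends $z\in U$ to the subspace $z^{-1}T_zU$ of $\operatorname{Lie}\TT$.

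\subsection{Extension of Morphisms}

\begin{proposition}\label{prop:extend}
Let $\psi:U\to G$ be a morphism to a projective variety. Every sufficiently fine $P$ has the following properties.
\begin{enumerate}
\item $\dim(\ol U\cap O_\sigma)\le k-\dim\sigma$ for every cone $\sigma$.
\item If $\psi$ has only finitely many limits along the arcs of $[y]$, then $\psi$ is regular on $X$ at $\lim y$.
\end{enumerate}
\end{proposition}

\begin{proof}
We follow \cite{Tevelev}. Let $\Gamma\subset\TT\times G$ be the graph of $\psi$, and let $\Gamma_0$ be its closure in $P_0\times G$ for some projective toric variety $P_0$. The translates $p^{-1}\Gamma_0$ define an equivariant map from $\TT$ to a Hilbert scheme. It extends to every sufficiently fine $P$. Pull back the universal family and restrict it to $\TT\times G$. The result is flat over $P$, so it is the closure of its part over $\TT$, namely
\[ \mathcal Z=\{(p,s,g)\in P\times\TT\times G\mid (sp,g)\in\ol\Gamma\}. \]
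Here $\ol\Gamma$ is the closure of $\Gamma$ in $P\times G$. The nonempty fibers of $\mathcal Z\to P$ have dimension $k$, which gives (1).

Let $p$ be the limit of $y$ in $\ol U$, and let $(p,g)\in\ol\Gamma$. Pull $\mathcal Z$ back along $y$. By curve selection, the point $(1,g)$ of the special fiber is the limit of an arc $(s,\psi(sy))$, and $sy\in[y]$. So under the hypothesis of (2) the fiber of $\ol\Gamma\to\ol U$ over $p$ is finite. This map is then finite and birational near $p$, and the normalization factors through it.
\end{proof}

For a tuple $g=(g_j)$ of regular functions on $U$, put $\|g(y)\|=\max_j|g_j(y)|$.

\begin{lemma}\label{lem:product}
Let $g^{(1)},\dots,g^{(n)}$ be tuples of regular functions on $U$. If $\prod_i\|g^{(i)}\|$ is a nonzero constant on $[y]$, then the map to projective space defined by $g^{(1)}$ has only finitely many limits along the arcs of $[y]$.
\end{lemma}

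\begin{proof}
Write the constant as $|c|$, and let $y$ and $c$ be defined over the fraction field of $R=\C\{t^{1/e}\}$. Let $\mathcal X$ be the normalized closure of $y^{-1}U$ in $\TT_R$. The arcs of $[y]$ are those which specialize to one of the finitely many points $p\in\mathcal X$ above the identity of the special fiber.

Fix such a $p$, and consider the products $h=c^{-1}g^{(1)}_{j_1}\cdots g^{(n)}_{j_n}$. If some $h$ were not regular at $p$, then by normality its polar divisor would contain $p$. The closure of its graph would contain $(p,\infty)$, and curve selection would give an arc of $[y]$ with $|h|>1$. So all these products are regular at $p$. On a given arc through $p$ one of them has norm one, and that product is a unit at $p$. Dividing by it shows that every $g^{(1)}_j/g^{(1)}_{j_1}$ is regular at $p$. Hence the limit depends only on $p$.
\end{proof}

\subsection{A Criterion for Toroidality}

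\begin{proposition}\label{prop:gauss}
Suppose that $P$ satisfies Proposition~\ref{prop:extend}(1) and that the Gauss map is regular at $x\in X$. Then $X$ is toroidal at $x$, with roots of characters as coordinates.
\end{proposition}

\begin{proof}
Let $x$ lie over $O_\sigma$, with $\dim\sigma=r$, and let $L$ be the cocharacter lattice. The tropicalization of $\ol U\cap O_\sigma$ is a finite union of cones of dimension at most $k-r$ in $L_{\mathbb R}/\langle\sigma\rangle$. The preimages of their spans are finitely many subspaces of $L_{\mathbb R}$ of dimension at most $k$. A generic linear map $L_{\mathbb Q}\to\mathbb Q^k$ is injective on each of them, and also on the value of the Gauss map at $x$.

Change the basis of $\mathbb Q^k$ so that the rays of $\sigma$ go to the first $r$ coordinate rays, and clear denominators. We obtain characters defining a morphism
\[ \pi=(\chi_1,\dots,\chi_k):X\longrightarrow\mathbb A^r\times\mathbb G_m^{k-r} \]
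near $x$. The preimage of the torus is $U$, and the fiber through $x$ lies over $O_\sigma$. The first genericity condition makes the induced map proper, hence finite, on $\ol U\cap O_\sigma$. So $\pi$ is quasi-finite at $x$. The second condition makes $\pi$ \'etale on $U$ near $x$.

Thus the germ of $X$ is a normal finite cover of a polydisc, branched only over the first $r$ coordinate hyperplanes. By Abhyankar's lemma it is a quotient of a cover obtained by extracting roots of $\chi_1,\dots,\chi_r$.
\end{proof}

\section{Dynamical Systems on the Berkovich Tree}\label{sec:dyn}

Fix $f\in\Rat_d(K)$.

\subsection{The Identity Locus}

For $F=f^n$ and an affine coordinate $z$, put
\[ \xi=(F(z)-z)\,\partial_z,\qquad I_n=\{v\in\HH\mid|\xi|_v<1\},\qquad I=\bigcup_nI_n . \]
For a rational function or differential $\omega$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
|F^*\omega-\omega-\mathcal L_\xi\omega|_v\le|\xi|_v^2\,|\omega|_v,\qquad|\mathcal L_\xi\omega|_v\le|\xi|_v\,|\omega|_v\qquad(v\in I_n),
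\end{equation}
where $\mathcal L$ is the Lie derivative. So $v\in I_n$ if and only if $|F^*h-h|_v<|h|_v$ for all nonzero functions $h$, and $I_n$ does not depend on $z$. A type II point lies in $I_n$ exactly when $F(v)=v$ and $F_v=\mathrm{id}$. The set $I_n$ is open, and $f$ permutes its points with local degree one.

The first assertion of the next lemma is known; see \cite{Rumely} and \cite{FaberPatra}.

\begin{lemma}\label{lem:boundary}
Let $w$ be a boundary point of a component of $I_n$, and let $D^*$ be the direction at $w$ toward that component. Then $F(w)=w$, $F_w\ne\mathrm{id}$, and $F_w$ fixes $D^*$ with multiplier one. Consequently every component of $I_n$ is a component of $I$.
\end{lemma}

\begin{proof}
The function $|\xi|$ reaches the value one at $w$ with nonzero slope, so $w$ is of type II. Take a coordinate in which $D^*=\{|z|<1\}$. The function $F(z)/z-1$ has norm one at $w$ and smaller norm just inside $D^*$. Its reduction is therefore nonzero and vanishes at $0$. This proves the first assertion. No iterate of $F_w$ is the identity, so $w\notin I$.
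\end{proof}

The \emph{order} of a component of $I$, and of its points, is the least $n$ for which it lies in $I_n$. It is constant along a cycle of components.

\begin{proposition}\label{prop:count}
The set $I$ has at most $2d-2$ cycles of components.
\end{proposition}

\begin{proof}
Say that an orbit is \emph{trapped} by $(w,D^*)$ if, along some arithmetic progression of times, it lies in directions at $w$ which differ from $D^*$ and converge to $D^*$ in $\PP^1_w$. By (D), it is then trapped by $(f(w),f_w(D^*))$ along a tail of the shifted progression.

Let $\Omega_0$ be a component of $I_n$. The path from a point of $\Omega_0$ to a critical point of $F$ must leave $\Omega_0$. Let $w$ be the exit point and $D^*$ the direction at $w$ toward $\Omega_0$. There is a direction $D$ at $w$ which contains a critical point of $F$ and has an infinite $F_w$-orbit converging to $D^*$. If $\deg F_w\ge2$, this is Fatou's theorem on parabolic basins. Otherwise $F_w$ is a translation, and we take the direction in which the path continues. By (P), all forward images of $D$ contain postcritical points. By (D), the map $F$ sends all but finitely many of them isomorphically to the next. Hence $(w,D^*)$ traps a critical orbit of $f$.

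Suppose that two components give the same critical orbit, trapped by $(w,D^*)$ and $(w',D'^*)$. After replacing the second component by an image under $f$, the two progressions have infinitely many common terms. If $w\ne w'$, then all but one of the directions at $w$ lie in a single direction at $w'$, which is impossible. So $w=w'$ and $D^*=D'^*$, and the components coincide.
\end{proof}

\subsection{The Contraction Principle}

\begin{definition}\label{def:lattes}
A \emph{Latt\`es cycle} of $f$ is the orbit of either
\begin{enumerate}
\item a type II point fixed by an iterate whose tangent map is a flexible Latt\`es map, or
\item a segment of $\HH$ which an iterate maps onto itself as a tent map with $m\ge2$ full laps, all of slope $\pm m$.
\end{enumerate}
\end{definition}

Recall that a map $g$ of degree at least two is a flexible Latt\`es map if $g^*\theta=c\,\theta$ with $c>0$, for some quadratic differential $\theta$ with four simple poles and no other poles (\cite{Milnor}).

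\begin{theorem}\label{thm:contraction}
Let $q\in\QQ$ and let $\epsilon$ be a root of unity with $\|q-\epsilon f_*q\|\le1$. Suppose that the hull of the poles of $q$ contains no Latt\`es cycle, and put $S=\{|q|>1\}$. Then:
\begin{enumerate}
\item $f(S)=S$, and $|(f^j)^*q-\epsilon^jq|\le1$ on $S$ for all $j\ge0$;
\item every component of $S$ contains a type II point with three directions which, together with all their forward images, contain poles of $q$;
\item $S\subset I$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: there is no cancellation.} Pushing forward the area form $|q_t|$ preserves its mass. Hence Lemma~\ref{lem:remove}(3) gives
\begin{equation}\label{eq:area}
\int\bigl(f_{t*}|q_t|-|f_{t*}q_t|\bigr)\le\int|q_t-\epsilon f_{t*}q_t|=O(\log(1/t)).
\end{equation}
Let $u$ be of type II, and take a small disc in $\PP^1_u$ avoiding a suitable finite set. On this disc the inverse branches of $f_t$ converge to those of the maps $f_w$ with $f(w)=u$. Consider two branches belonging to points of $S$, possibly the same point. The pullbacks of $q_t$ are
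\[ a_t=t^{-\alpha}(a+o(1)),\qquad b_t=t^{-\beta}(b+o(1)),\qquad\alpha\ge\beta>0 . \]
The integrand on the left of \eqref{eq:area} is nonnegative, and on the disc it is at least $|a_t|+|b_t|-|a_t+b_t|$. If $a/b$ failed to be positive real somewhere, the integral would be at least a positive multiple of $t^{-\beta}$. So the holomorphic function $a/b$ is a positive constant.

It follows that $|f_*q|_u=\max_{f(w)=u}|q|_w$ whenever this maximum exceeds one. Since $\|q-\epsilon f_*q\|\le1$, the map $f$ sends the type II points of $S$ onto themselves, and for each of them
\begin{equation}\label{eq:coherent}
|q|_{f(w)}\ge|q|_w,\qquad f_w^*\wt q_{f(w)}\in\epsilon\,\mathbb R_{>0}\cdot\wt q_w .
\end{equation}

\emph{Step 2: the norm is invariant.} By \eqref{eq:slope} and \eqref{eq:coherent}, the function $\log|q|_{f(w)}-\log|q|_w$ is a nonnegative constant on each component of $S$. The map $f$ acts surjectively on the finite set of components, so it permutes them. Since $|q|$ is bounded, all the constants vanish. In particular $f$ maps boundary points of $S$ to boundary points. Each component is thus a component of the preimage of the next one, and maps onto it with constant degree.

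\emph{Step 3: this degree is one.} Let $S_0$ be a component of $S$, and let $E$ be a component of the maximum set of $|q|$ on $S_0$. Choose $G=f^l$ with $\epsilon^l=1$ which preserves $S_0$ and each component of that maximum set. Then $G^{-1}(E)\cap S_0=E$. Let $e$ be the degree of $G$ on $S_0$, and suppose $e\ge2$.

Let $Z$ be the finite set of directions, at points of $E$, which are zeros of $\wt q$. By \eqref{eq:coherent}, the number $\ord_D\wt q+2$ is $m_D$ times the corresponding number for the image of $D$. So the preimages over $E$ of an element of $Z$ lie in $Z$. Since $Z$ is finite, each element has exactly one preimage, of multiplicity $e$, and $G$ permutes $Z$. Going around a cycle multiplies $\ord+2$ by a positive power of $e$. Hence $Z$ is empty.

The pole orders of $\wt q$ therefore sum to four at every type II point of $E$. So $E$ is a point or a segment. If $E=\{v\}$, then $\wt q_v$ has four simple poles, and $G_v$ is a flexible Latt\`es map by \eqref{eq:coherent}.

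Suppose $E$ is a segment. The directions along $E$ are the double poles, and these pull back to double poles. So $G$ maps end points to end points and folds only over end points. At an interior point we have $\wt q=c\,dz^2/z^2$, with the same leading coefficient at both double poles. Pullback multiplies such a coefficient by $m_D^2$. By \eqref{eq:coherent}, the slopes of $G$ on the two sides of an interior point have the same absolute value. Hence $G|_E$ is a tent map with $m$ full laps of slope $\pm m$, and $e=m^2$.

In both cases we have found a Latt\`es cycle in the hull of the poles. So $e=1$, and $f$ is a bijection of $S$ with local degree one. Now \eqref{eq:push} gives $|f^*q-\epsilon q|\le1$ on $S$, and (1) follows.

An iterate of $G$ fixes an extremal point $v$ of $E$. By Lemma~\ref{lem:max}, $\wt q_v$ has at least three poles, and by \eqref{eq:coherent} poles go to poles. This proves (2). The return map at $v$ is a M\"obius map permuting these poles, so $v\in I$.

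\emph{Step 4: the component $S_0$ lies in $I$.} Choose $n$ with $v\in I_n$ and $\epsilon^n=1$. If $S_0\not\subset I_n$, then $S_0$ contains a boundary point of $I_n$. In that case the open subset
\[ Y=\{u\in I_n\mid|q\xi|_u>1\} \]
of $S$ is nonempty. On $Y$, assertion (1) and \eqref{eq:taylor} give $|\mathcal L_\xi q|<|q\xi|$. Since $\xi\cdot\mathcal L_\xi q=d(q\xi^2)$, the function $q\xi^2$ has constant reduction at every type II point of $Y$. In particular $\wt q$ is a multiple of $\wt\xi^{-2}$ and has no simple pole.

By \eqref{eq:slope}, $|q\xi^2|$ equals a constant $c$ on a component $Y_0$ of $Y$. On $Y_0$ we have $|\xi|<\min(1,c)$, with equality on $\partial Y_0$. Thus $|q|=c|\xi|^{-2}$ is larger on $Y_0$ than on its boundary. Lemma~\ref{lem:max} gives a point of $Y_0$ where $\wt q$ has a simple pole, a contradiction.
\end{proof}

\subsection{The Reverse Estimate}

\begin{lemma}\label{lem:reverse}
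Let $\Theta$ be a closed subset of $I_n$ which is a finite union of subtrees with end points of type II. Let $q\in\QQ$ satisfy $|q|\le1$ on $\ol\Theta\setminus\Theta$. Suppose that at each type II point of $\Theta$ with $|q|>1$, the form $\wt q\,\wt\xi$ has no pole in a direction leaving $\Theta$. Then $|F^*q-q|\le1$ on $\Theta$.
\end{lemma}

\begin{proof}
By \eqref{eq:taylor} it suffices to show that the $1$-form $q\xi$ has norm at most one on $\Theta$. Suppose not. On $\ol\Theta$ we have $|q\xi|\le|q|$, and $|q|$ tends to zero at infinite ends. So $|q\xi|$ attains its maximum over $\Theta$ on a compact finite forest in $\Theta$. At an extremal point of this forest, \eqref{eq:slope} and the hypothesis show that $\wt q\,\wt\xi$ has at most one pole, which is simple. No nonzero $1$-form on $\PP^1$ has this property.
\end{proof}

\begin{corollary}\label{cor:contraction}
If $f$ has no Latt\`es cycle, then $\|q-f_*q\|\ge\sup_{v\notin I}|q|_v$ for all $q\in\QQ$. There is an $n$ with $I=I_n$, and equality holds with $F=f^n$ in place of $f$.
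\end{corollary}

\begin{proof}
The inequality follows from Theorem~\ref{thm:contraction}(3) by scaling, and $n$ exists by Proposition~\ref{prop:count}. Suppose $|q|\le1$ outside $I$. Then $|F_*q-q|\le1$ outside $I$ by \eqref{eq:push}. On $I$ we have $|F_*q-q|=|F^*F_*q-F^*q|\le1$, by \eqref{eq:push} and Lemma~\ref{lem:reverse} with $\Theta=I$.
\end{proof}

\section{The Structure Theorem}\label{sec:structure}

\subsection{Portraits and the Statement of the Theorem}

\begin{definition}\label{def:portrait}
A \emph{portrait} consists of finite sets $B$ and $C$, a map $\varphi:C\to B$, and multiplicities $m:C\to\mathbb Z_{>0}$. With $A=B\cap C$, we require the following.
\begin{enumerate}
\item $\sum_{\varphi(c)=b}m(c)=d$ for all $b\in B$, and $\sum_c(m(c)-1)=2d-2$.
\item $\#A\ge3$, and $A$ contains every \emph{critical} label, that is, every $c$ with $m(c)>1$.
\item Some critical label has an iterate in $B\setminus A$.
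\end{enumerate}
A marked map is a rational map $f$ together with injections $b\mapsto x_b$ of $B$ and $c\mapsto x_c$ of $C$ into $\PP^1$, agreeing on $A$, such that $f$ sends $x_c$ to $x_{\varphi(c)}$ with local degree $m(c)$. We write $U$ for the space of marked maps up to conjugation.
\end{definition}

Condition (3) only excludes postcritically finite portraits. We often identify labels with marked points.

The corresponding Hurwitz space is a closed subvariety of $M_{0,B}\times M_{0,C}$, finite \'etale over $M_{0,B}$. Its cotangent space is $Q(B)$, and the codifferential of its projection to $M_{0,C}$ is $f_*$ (\cite{DH}). The space $U$ is the equalizer of its two maps to $M_{0,A}$. Hence the cotangent space of $U$ is the cokernel of
\[ 1-f_*:Q(A)\longrightarrow Q(B). \]
Over $\C$ this operator is injective unless $f$ is a flexible Latt\`es map whose postcritical set lies in $A$ (\cite{DH}, \cite{Epstein}). Condition (3) excludes that case. So $U$ is smooth of pure dimension $k=\#B-\#A$.

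Let $\TT$ be the torus with one coordinate for each cross-ratio of $B$ and each cross-ratio of $C$. Then $U$ is closed in $\TT$, and Section~\ref{sec:toric} applies. We take $P$ fine enough for all coordinates to extend to maps to $\PP^1$. Then $X$ maps to $\ol M_{0,B}\times\ol M_{0,C}$.

\begin{definition}\label{def:saturated}
Let $y\in U(K)$, with underlying map $f$. A direction at a type II point of $I$ is \emph{persistent} if it and all its images under the tangent maps meet $A$. An \emph{anchor} is a type II point of $I$ with at least three persistent directions. Let $\Omega$ be the union of the components of $I$ which contain an anchor, and put
\[ \Theta=\{v\in\Omega\mid f^j(v)\in T_A\text{ for all }j\ge0\}. \]
A \emph{free disc} is a non-persistent direction at a type II point of $\Theta$. The arc $y$ is \emph{saturated} if no free disc contains a critical point. It is \emph{regular} if it is saturated and $T_A$ contains no Latt\`es cycle.
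\end{definition}

\begin{theorem}\label{thm:main}
For every portrait and every sufficiently fine $P$, the variety $X$ is toroidal at the limit of every regular arc. The coordinates are monomials in cross-ratios with rational exponents.
\end{theorem}

\subsection{Residue Classes}

We normalize three labels of $A$ to $\infty,0,1$, with a critical label at $\infty$.

\begin{lemma}\label{lem:class}
Let $y'\in[y]$, with map $f'$ and marked points $x'_a$. The rule $\zeta(x_a,r)\mapsto\zeta(x'_a,r)$ identifies the trees $T_A$ of $y$ and $y'$ isometrically. The coordinates $(z-x_a)/s$ and $(z-x'_a)/s$ identify their spheres, respecting the positions of the labels.

Written in such coordinates at any two type II points $v,u\in T_A$, the maps $f$ and $f'$ have the same coefficientwise limit in $\PP^{2d+1}$. In particular $f(v)=u$ if and only if $f'(v)=u$, and then $f_v=f'_v$.
\end{lemma}

\begin{proof}
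For finite marked points which are both in $B$ or both in $C$, the difference $x_a-x_b$ is, up to sign, a product of cross-ratios. So it has the same leading term as $x'_a-x'_b$. This gives the identifications. For a finite label $b\in A$,
\[ f(z)-x_b=\kappa_b\prod_{\varphi(c)=b}(z-x_c)^{m(c)}\prod_{\varphi(c)=\infty}(z-x_c)^{-m(c)}, \]
where the factor with $x_c=\infty$ is omitted. Evaluating at a label whose image is neither $b$ nor $\infty$ expresses $\kappa_b$ as a monomial in such differences. After the substitution $z=x_a+sw$, every factor has the same leading form for $y$ and $y'$.
\end{proof}

The proof did not use condition (3) of Definition~\ref{def:portrait}.

\subsection{Free Discs}

Let $y$ be a regular arc. The anchors are branch points of $T_A$, so there are finitely many. Fix a common multiple $n$ of their orders, and put $F=f^n$.

The map $f$ permutes the components of $\Omega$ by isometries, and $T_A$ is convex. Hence $\Theta$ meets each component of $\Omega$ in a subtree of $T_A$ containing its anchors. A direction at a point of $\Theta$ is persistent exactly when it points along $\Theta$. It follows that $\Theta$ is the union of those components of
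\[ \{v\in I\mid f^j(v)\in T_A\text{ for all }j\ge0\} \]
which contain an anchor. By Lemma~\ref{lem:class}, the anchors, their orders, the forest $\Theta$ and the labels in each free disc are the same for all arcs of $[y]$. So are the Latt\`es cycles in $T_A$. In particular every arc of $[y]$ is regular.

Let $W\subset\HH$ be the union of $\Theta$ and the free discs. It contains $\Omega$.

\begin{lemma}\label{lem:free}
The map $f$ permutes the free discs by isomorphisms. They are disjoint from $\Theta$ and from each other. Hence $f$ is a bijection of $W$ with local degree one.
\end{lemma}

\begin{proof}
The first assertion follows from saturation and (D). Suppose that a free disc $D$ meets $\Theta$. It then contains a whole component of $\Theta$, hence an anchor, hence a persistent direction. As all iterates of $f$ are isomorphisms on $D$, the disc $D$ would be persistent. So no free disc meets $\Theta$. Two distinct open discs, neither of which contains the boundary point of the other, are disjoint.
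\end{proof}

\subsection{The Defect of Transversality}

For lattices $L\subset L'$ in a $K$-vector space, let $[L':L]$ be the inverse of the absolute value of the determinant of the inclusion. It depends only on the module $L'/L$ and is multiplicative in direct sums.

For $\epsilon^n=1$, write $1-\epsilon f_*:Q(A)\to Q(B)$ as a matrix in bases of $Q(A)^\circ$ and $Q(B)^\circ$. Let $J_\epsilon(y)$ be the largest absolute value of its maximal minors. Define
\[ \Lambda^+=\left\{q\in\QQ\ \middle|\ \begin{aligned}&|q|_v\le1\text{ for all }v\notin W,\\ &\rho_D(q)\le1\text{ for all open discs }D\text{ contained in a free disc}\end{aligned}\right\}, \]
and put $\Lambda=\Lambda^+\cap Q(A)$.

Let $A'\subset A$ be obtained by deleting all but one of the labels in each free disc that meets $A$. It contains $\infty$, by saturation. Every persistent direction at a point of $\Theta$ meets $A'$, because it contains each free disc that it meets. In particular $\#A'\ge3$.

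\begin{lemma}\label{lem:lambda}
We have $\Lambda^+=(\Lambda^+\cap Q(A'))+\QQ^\circ$.
\end{lemma}

\begin{proof}
Let $q\in\Lambda^+$, and let $D$ be an open disc disjoint from $A'$, with boundary point $v$. If $v\notin W$, then $\rho_D(q)\le|q|_v\le1$. If $v\in\Theta$, then $D$ is free. If $v$ lies in a free disc, then so does $D$, because $\infty\notin D$. So Lemma~\ref{lem:remove}(1) applies.
\end{proof}

\begin{proposition}\label{prop:defect}
Each $J_\epsilon(y)$ is nonzero, $\Lambda$ is a lattice, and
\[ \prod_{\epsilon^n=1}J_\epsilon(y)^{-1}=[\Lambda:Q(A)^\circ]. \]
\end{proposition}

\begin{proof}
Put $L_\epsilon=\{q\in Q(A)\mid\|q-\epsilon f_*q\|\le1\}$. We first show that $L_\epsilon\subset\Lambda$. Let $q\in L_\epsilon$. By Theorem~\ref{thm:contraction}, each component of $S=\{|q|>1\}$ lies in $I$ and contains an anchor. So $S\subset\Omega\subset W$.

Let $D$ be contained in a free disc, with boundary point $v$. If $v\notin S$, then $\rho_D(q)\le1$. Otherwise choose $j$ with $f^j(D)\cap A=\emptyset$. Then $(f^j)^*q$ is holomorphic on $D$, and Theorem~\ref{thm:contraction}(1) gives $\rho_D(q)\le1$. This proves the inclusion.

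Since $W\ne\HH$, the module $\Lambda$ contains no line. Hence $1-\epsilon f_*$ is injective. By the theory of elementary divisors, $L_\epsilon$ is a lattice with $[L_\epsilon:Q(A)^\circ]=J_\epsilon(y)^{-1}$.

Next let $q\in\Lambda^+$. By Lemma~\ref{lem:free} and \eqref{eq:push},
\begin{equation}\label{eq:onW}
|f_*q|\le1\text{ outside }W,\qquad|f^*f_*q-q|\le1\text{ on }W,
\end{equation}
and the same holds for $F$. Since $\rho$ is preserved by isomorphisms of discs, it follows that $f_*q\in\Lambda^+$.

We claim that $r=F_*q-q$ lies in $\QQ^\circ$. Lemma~\ref{lem:reverse} applies to $q$ and $\Theta$. Indeed, $\ol\Theta\setminus\Theta$ lies outside $W$. In a free direction $D$ at a point with $|q|>1$, the differential $\wt q$ has no pole because $\rho_D(q)\le1$. The field $\wt\xi$ has no pole there because $F(D)=D$ and $\infty\notin D$. That lemma and \eqref{eq:onW} give $|r|=|F^*r|\le1$ on $\Theta$.

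If $\|r\|>1$, then by Lemma~\ref{lem:max} there is a point with $|r|>1$ at which $\wt r$ has three poles. As $r\in\Lambda^+$, this point lies in $W\setminus\Theta$, that is, in a free disc. But there only the direction of $\infty$ can be a pole of $\wt r$. This proves the claim.

Thus $f_*$ acts on $\Lambda^+/\QQ^\circ$, and its $n$-th power is the identity. By Lemma~\ref{lem:lambda}, this module is $\Lambda/Q(A)^\circ$. Since $n$ is invertible in $\OO$, it is the direct sum of its eigenspaces, which are the modules $L_\epsilon/Q(A)^\circ$. The formula follows.
\end{proof}

\begin{proposition}\label{prop:tropical}
The index $[\Lambda:Q(A)^\circ]$ is constant on $[y]$.
\end{proposition}

\begin{proof}
We use the same set of labels $A'$ for all arcs of $[y]$. By Lemma~\ref{lem:lambda}, the index equals $[\Lambda':Q(A')^\circ]$, where $\Lambda'=\Lambda^+\cap Q(A')$. For $q\in Q(A')$ the norm $|q|$ decreases away from $T_A$, and a point outside $W$ retracts to a point of $T_A\setminus W$. Moreover, $q$ has at most one pole in each free disc. So $\Lambda'$ is defined by the conditions
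\[ |q|_v\le1\quad(v\in T_A\setminus W),\qquad r_a\,|\res_aq|\le1, \]
where $a$ runs over the points of $A'$ in free discs and $r_a$ is the radius of the free disc containing $a$. The lattice $Q(A')^\circ$ is defined by $|q|_v\le1$ for $v\in T_A$.

Write $q=h(z)\,dz^2/\prod_{a\in A'\setminus\{\infty\}}(z-x_a)$, where $\deg h<l:=\#A'-3$. Each of the two lattices is then given by conditions $\gamma(v)\,|h(z)|\le1$ for all $z$ in the closed disc $v$. Here $v$ ranges over a set $V$ of type II points of $T_A$ and points of $A'$, the latter regarded as discs of radius zero. The weight $\gamma(v)$ is a monomial in radii and in distances between marked points.

For a lattice defined by bounds on linear forms, the dual lattice is spanned by those forms, and its volume is the supremum of their determinants. By Vandermonde's formula, this supremum is
\[ \sup_{v_1,\dots,v_l\in V}\ \prod_i\gamma(v_i)\prod_{i<j}\operatorname{diam}(v_i\cup v_j). \]
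By Lemma~\ref{lem:class}, this number is the same for all arcs of $[y]$. The index is the ratio of two such numbers.
\end{proof}

\subsection{Proof of the Structure Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $P$ as in Proposition~\ref{prop:extend} for the Gauss map, and let $y$ be a regular arc. By Lemma~\ref{lem:remove}(2), there are cross-ratio differentials $\alpha_i$ and $\beta_j$ which form bases of $Q(A)$ and $Q(B)$ on all of $U$, and bases of the unit balls at every arc of $[y]$. In these bases the maximal minors of $1-\epsilon f_*$ are regular functions on $U$. They form a tuple of norm $J_\epsilon$ on $[y]$.

For $\epsilon=1$ we enlarge this tuple to the functions
\[ \frac{\bigwedge_i(1-f_*)\alpha_i\ \wedge\ d\log\chi_1\wedge\dots\wedge d\log\chi_k}{\bigwedge_j\beta_j}, \]
where $\chi_1,\dots,\chi_k$ run over the coordinates of $\TT$. These are the Pl\"ucker coordinates of the Gauss map. Each $d\log\chi$ is a cross-ratio differential or the pushforward of one, so it lies in $Q(B)^\circ$. Hence the enlarged tuple still has norm $J_1$.

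By Propositions~\ref{prop:defect} and~\ref{prop:tropical}, the product $\prod_\epsilon J_\epsilon$ is a nonzero constant on $[y]$. By Lemma~\ref{lem:product}, the Gauss map has finitely many limits along $[y]$. It is regular at $\lim y$ by Proposition~\ref{prop:extend}, and Proposition~\ref{prop:gauss} completes the proof.
\end{proof}

\section{Levels, Rescaling Limits and Iteration}\label{sec:conseq}

\subsection{Saturation at High Levels}

Let $f\in\Rat_d(K)$ be a map which is not postcritically finite. For each $N\ge2$, it determines a portrait of level $N$, which records the critical orbit relations of $f$ up to time $N$. It also determines an arc $y_N$ in the corresponding space $U$.

\begin{theorem}\label{thm:levels}
The arc $y_N$ is saturated for all large $N$. For each $N_0\ge2$, it is saturated for at least one of the levels $N=(6d-6)^jN_0$, $0\le j\le2d-2$. If $f$ has no Latt\`es cycle, then at these levels $X$ is toroidal at $\lim y_N$.
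\end{theorem}

\begin{proof}
Suppose that $y_N$ is not saturated. Then some free disc contains a critical point. Let $n$ be the order of the component of $\Omega$ to which it is attached. The disc is periodic as a direction, with period dividing $n$. If $n\le N$, then it and all its images meet $A$ by (P), which is impossible. So $n>N$.

An anchor in this component has some period $p$, and its return map is a rotation of order $r$, with $n=pr$. Each point in its cycle has valence at least $\max(3,r)$ in $T_A$. The valences minus two add up to $\#A-2$. Hence
\[ n\le3p\max(1,r-2)<3\,\#A\le(6d-6)N . \]
So $I$ has a component whose order lies strictly between $N$ and $(6d-6)N$. By Proposition~\ref{prop:count}, at most $2d-2$ orders occur. This proves both statements on saturation, and Theorem~\ref{thm:main} gives the last one.
\end{proof}

\subsection{Polynomials}

\begin{theorem}\label{thm:poly}
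Suppose that the portrait has a fixed label of multiplicity $d$. Then for every sufficiently fine $P$, the variety $X$ is toroidal at every point.
\end{theorem}

\begin{proof}
Every point of $X$ is the limit of an arc, so it suffices to show that all arcs are regular. Put the fixed label at $\infty$. At a type II point $v\in I$ the direction of $\infty$ is persistent. The other directions together contain $\deg f_v-1=0$ critical points. So the arc is saturated.

The tangent maps are polynomials, so none is a Latt\`es map. A polynomial also preserves strict inclusions of discs. If an iterate maps a segment onto itself, then the largest disc of the segment is fixed and has no other preimage in the segment. A tent map with at least two full laps has no such point. So there is no Latt\`es cycle.
\end{proof}

\subsection{Rescaling Limits}

\begin{proposition}\label{prop:record}
Let $y$ be an arc for a portrait of level $N$. Let $g$ be a rescaling limit of period $p<N/2$ which is not conjugate to $z^{\pm e}$. Then the spheres in its cycle are components of the limiting stable curves, and $\lim y$ determines the maps between them.
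\end{proposition}

\begin{proof}
Let $g=(f^p)_v$, and let $V$ be its set of critical values. As $g$ is not a monomial, $V\cup g(V)$ has at least three points. By (D) and (P), each of these directions contains some $f^i(c)$ with $c$ critical and $i\le2p<N$. So $v$ is a branch point of $T_A$. The same applies to the rest of the cycle: a totally invariant pair for one return map would give such a pair for all of them.

Choose labels $b_0,b_1,b_\infty\in A$ in distinct directions at $f(v)$, and use them as $0,1,\infty$ on $\PP^1_{f(v)}$. The divisors of $f_v$ and $f_v-1$ are the specializations to $\PP^1_v$ of $f^*(b_0-b_\infty)$ and $f^*(b_1-b_\infty)$. They can be read off from the limit in $\ol M_{0,C}$, and together they determine $f_v$.
\end{proof}

\subsection{The Iteration Morphisms}

We use two results of \cite[\S\S3.2, 6.3, 6.4]{Gotou}. First, sending a map of degree $e$ to its orbit cycle in $\PP^{2e+1}$ is a morphism $\rat_e\to Y_e$, and these three-dimensional cycles have degree $e^3-e$. Second, for an arc $F$, each component of the limit cycle is the closure of the orbit of a coefficientwise limit $\lim\gamma^{-1}F\gamma$ with finite stabilizer.

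\begin{theorem}\label{thm:iterate}
For a portrait of level $N\ge4n$ and every sufficiently fine $P$, the map $f\mapsto f^n$ extends to a morphism $X\to Y_{d^n}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:extend}, it suffices to show that the limit cycle of $F=f^n$ takes finitely many values on each residue class $[y]$. Let $A^*$ be the set of critical points and critical values of $F$. It has at least three points, since $f$ is not a monomial. Put $B^*=A^*\cup F(A^*)$ and $C^*=F^{-1}(B^*)$. As $N\ge4n$, both sets lie in $f^{-2n}(B)$, and $f^{2n}$ is branched only over $B$.

The cross-ratios of $f^{-2n}(B)$ are therefore units on a finite \'etale cover of $M_{0,B}$. Near a point of $\ol M_{0,B}$, the boundary is a normal crossing divisor whose branches are defined by cross-ratios. On a Kummer cover, each branch of such a unit is a monomial in roots of those cross-ratios times a nonvanishing holomorphic function. So its leading term takes finitely many values on $[y]$. Hence the marked maps $(F,B^*,C^*)$ fall into finitely many residue classes.

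On each of these classes, the coefficientwise limits of $F$ at the points of $T_{A^*}$ are constant, by Lemma~\ref{lem:class}. We claim that the limit at a type II point $v\notin T_{A^*}$ has infinite stabilizer.

Choose a coordinate at $v$ in which $A^*$ lies in the direction $D_\infty$. By (D), we can write $F=M\circ F_0$, where $M$ is a M\"obius map and $F_0$ converges to the identity with a single hole at $\infty$. So the limit of $F$ is the limit matrix $\wt M$, possibly singular, multiplied by a form vanishing only at $\infty$. By (P), the disc $M(D_\infty)$ contains a critical value, so it meets $D_\infty$. Hence $\infty$ is an eigenline of $\wt M$. The limit is then stabilized by all invertible matrices $\alpha+\beta\wt M$, and by a Borel subgroup if $\wt M$ is scalar. This proves the claim.

So the set of orbits of limits with finite stabilizer is constant on each of these classes. It is finite, because these orbits lie in the support of the limit cycle. Only finitely many effective cycles of the given degree are supported on their closures.
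\end{proof}

\section{Example}\label{sec:example}

The following family shows why the identity locus cannot be avoided. Let $d\ge5$, take distinct $p_1,\dots,p_{d-1}\in\C$, and put
\[ f(z)=z+t\sum_{i=1}^{d-1}\frac1{z-p_i}. \]
In the coordinate $z=p_i+t^{1/2}u$ at $v_i=\zeta(p_i,|t|^{1/2})$, the map converges to $u+1/u$. These $d-1$ rescaling limits account for all critical points, which lie in the directions $u=\pm1$ and have infinite orbits.

At every level, $T_A$ is the star joining $v_0=\zeta(0,1)$ to the $v_i$, with legs attached at the $v_i$. On the edge toward $v_i$ we have $|\xi|=|t|/r^2$ at radius $r$. So $v_0$ is an anchor of order one, and $\Theta$ is the union of the segments $[v_0,v_i)$. The arc is regular.

Let $e$ be a cross-ratio differential formed from marked points near four different $p_i$. Then $\|e\|=1$, while $|e|\le|t|^{1/2}$ outside $W$. Hence $t^{-1/2}e\in\Lambda$, and the proof of Proposition~\ref{prop:defect} gives
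\[ \|e-f_*e\|\le|t|^{1/2}. \]
The reductions of these differentials span a space of dimension $d-4$. So the logarithmic differentials of the equations of $U$ lose rank by at least $d-4$ in the limit. Geometrically, the identity map of $\PP^1_{v_0}$ preserves the cross-ratios of its nodes automatically. Theorem~\ref{thm:main} shows that $X$ is nevertheless toroidal at this point.

\end{document}
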